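\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem*{conjecture}{Conjecture}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand*{\F}{\mathcal{F}}
\newcommand*{\TM}{\mathcal{M}}
\newcommand*{\PP}{\mathcal{P}}
\newcommand*{\E}{\mathbb{E}}
\newcommand*{\one}{\mathbf{1}}
\newcommand*{\mb}{\binom{n}{\lfloor n/2\rfloor}}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\dist}{dist}
\title{The forbidden subposet problem is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
We prove that no algorithm can tell, given a finite poset $P$, whether the middle levels of the Boolean lattice give an asymptotically largest $P$-free family. Thus the posets that satisfy the conjecture of Bukh and of Griggs and Lu admit no effective classification.
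\end{abstract}

\section*{Introduction}
An \emph{embedding} of a poset $P$ into a set family $\F$ is an injection $\pi\colon P\to\F$ with $\pi(x)\subset\pi(y)$ whenever $x\leq y$. If there is none, $\F$ is \emph{$P$-free}. Let $\ex(P,n)$ be the maximum size of a $P$-free family of subsets of $[n]=\{1,\dotsc,n\}$. Let $l(P)$ be the largest number of consecutive levels whose union is $P$-free in every Boolean lattice. Allowing non-consecutive levels, as in \cite{Bukh}, gives the same number, since a copy of $P$ can be spread out by adding dummy elements. Bukh \cite{Bukh} proposed the following analogue of the Erd\H{o}s--Stone--Simonovits theorem. Griggs and Lu \cite{GL} proposed it with error term $o(1)$.

\begin{conjecture}
Every finite poset $P$ satisfies $\ex(P,n)=\bigl(l(P)+O(1/n)\bigr)\mb$.
\end{conjecture}

Bukh proved this when the Hasse diagram of $P$ is a tree. The leading term is also correct for many crowns \cite{GL} and generalized diamonds \cite{GLL}. However, Ellis, Ivan and Leader \cite{EIL} showed that the conjecture fails for Boolean lattices of dimension at least four. Gerbner and Patk\'os found a counterexample of height two (see \cite{Tompkins}), and Tompkins \cite{Tompkins} showed that even the four-element diamond is a counterexample.

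Two questions remain: which posets satisfy the conjecture, and what should replace $l(P)$ for the others? We show that neither has an effective exact answer.

\begin{theorem}\label{main}
There is an algorithm that, given a Turing machine $\TM$, outputs a finite poset $P$ and the number $l(P)$, such that the following holds.
\begin{enumerate}
\item[(a)] If $\TM$ never halts, then $\ex(P,n)=\bigl(l(P)+O(1/n)\bigr)\mb$.
\item[(b)] If $\TM$ halts, then $\liminf_{n\to\infty}\ex(P,n)/\mb>l(P)$.
\end{enumerate}
\end{theorem}

So the posets satisfying the conjecture, with either error term, are not even recursively enumerable, and no algorithm compares the leading coefficient of $\ex(P,n)$ with a given integer. Let $\TM$ search for a contradiction in ZFC. If ZFC is consistent, we obtain a poset for which the conjecture is true but has no proof in ZFC.

Undecidability in extremal combinatorics has been studied by Hatami and Norine \cite{HN} for graph density inequalities, and by Li and Liu \cite{LL} for hypergraph Tur\'an problems. In those settings a finite configuration can be blown up into a dense one. That operation is not available in the middle of the Boolean lattice. Our source of undecidability is the theorem on subgroup tests of Bowen, Chapman, Lubotzky and Vidick \cite{BCLV} and of Bowen, Chapman and Vidick \cite{BCV}, which we use as a black box.

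\section*{Proof idea}
Take a long band of consecutive levels and empty two of them. Choose a sparse random collection of sets of linear size, called \emph{seeds}. Put the sets that contain a seed back into the two empty levels, and remove them from six other levels. Suppose that a seed inside a set survives the deletion of a random element with probability $y$. For suitable levels, spaced at multiples of $\Lambda$, the loss is to first order a positive multiple of $p(y^\Lambda)$, where
\begin{equation}\label{p}
\begin{split}
p(z)&=1-z-z^3+z^9+z^{11}+z^{13}+z^{14}+z^{15}\\
&=(1-z^2-z^3)^2(1-z+z^2)(1+z^2)(1+z^5).
\end{split}
\end{equation}
Because of the double root, seeds never help to first order, but for one value of $y$ they cost nothing. The size of the family is then decided by the sets that contain two seeds. We label the seeds by the vertices of a graph, and arrange a small gain when the two labels are adjacent and a small loss when they are equal. A net gain requires a graph of nearly full degree that obeys certain local rules. The existence of such a graph is undecidable.

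We forbid all posets of bounded size that occur in no family of this kind. Most of the work is to show that, when there is no suitable graph, no other family gains anything. The gain in the halting case may be arbitrarily small, so every error has to be charged to a proportional loss. At the end we merge the forbidden posets into one.

Several ingredients are borrowed. The random seeds resemble Talagrand's random monotone formulas \cite{Tal}, which were used for Boolean Ramsey numbers in \cite{GHM}. Grouping chains by their extreme members is due to Griggs, Li and Lu \cite{GLL}. Large antichains are used to force long intervals in \cite{GLL,Patkos}. The non-negative quantity $K$ below is in the style of flag algebras \cite{Raz}.

\section*{Proof of Theorem~\ref{main}}
The interval $[z,z']=\{S:z\subset S\subset z'\}$ has \emph{dimension} $|z'\setminus z|$. Its \emph{mass} is the expected number of members of $\F$ on a uniformly random maximal chain of the interval. A set on a chain that is not in $\F$ is a \emph{hole}. Recall that $|\F|/\mb$ is at most the mass of $[\emptyset,[n]]$. Given the smallest and the largest member of $\F$ on a random chain, the part between them is still uniform.

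We shall also use the following inequality of Bollob\'as and Thomason \cite{BT}. If $\sigma_j$ is the fraction of $j$-sets that lie in a family closed under taking subsets, then
\begin{equation}\label{bt}
\sigma_j^{1/j}\text{ is non-increasing in }j.
\end{equation}

\paragraph{Graphs.}
Let $\Sigma$ be a set of $q$ labels. A \emph{$\Sigma$-graph} is a finite set with a symmetric assignment of a set $c(i,j)\subset\Sigma$ to each pair of distinct vertices, such that every label forms a matching. Put $c(i,i)=*$. The subsets of $\Sigma$ and the symbol $*$ are the \emph{colours}.

\begin{lemma}\label{graphs}
From $\TM$ one can compute $\Sigma$, an integer $k\geq3$, a rational $\epsilon\in(0,1)$, and a list of $\Sigma$-graphs on at most $k$ vertices, with the following property. Call a $\Sigma$-graph \emph{valid} if none of its induced subgraphs is on the list. If $\TM$ halts, then in some non-empty valid graph every label is a perfect matching. Otherwise every valid graph satisfies
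\[
\sum_{i\neq j}|c(i,j)|\,x_ix_j\leq(1-\epsilon)q\|x\|^2\qquad\text{for all }x\geq0.
\]
\end{lemma}
\begin{proof}
The result of \cite{BCLV,BCV}, with all challenges of the test merged into one, is as follows. From $\TM$ one can compute a finite set $S$, a finite set $\mathcal W$ of words in the free group on $S$, a collection of accepted subsets of $\mathcal W$, and a rational $\lambda>0$. In an action of the free group, a point \emph{passes} if the set of words of $\mathcal W$ that fix it is accepted. If $\TM$ halts, then all points pass in some non-empty finite action. Otherwise at most a $1-\lambda$ fraction of the points pass in any finite action.

Let $\Sigma=S\times\{1,2\}$. In the words replace $s$ by $(s,1)(s,2)$ and $s^{-1}$ by $(s,2)(s,1)$, and let $k\geq3$ exceed their total length. A graph is valid if every vertex from which all the words can be traced passes. Every permutation is a product of two involutions. So an action on $X$ in which all points pass gives the required graph on $X\times\{0,1\}$, where each involution also flips the second coordinate.

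Suppose $\TM$ never halts, and put $\epsilon_0=\lambda/(kq)$. A valid graph on $t$ vertices has $\sum_{i\ne j}|c(i,j)|\leq(1-\epsilon_0)qt$. Otherwise, completing the matchings by fixed points would give an action in which fewer than $k\epsilon_0qt$ points fail. Applying this to the sets $\{i:x_i^2>u\}$ and integrating over $u$ gives $\sum|c(i,j)|\min(x_i,x_j)^2\leq(1-\epsilon_0)q\|x\|^2$. This sum and the same sum with $\max$ add up to at most $2q\|x\|^2$. By Cauchy--Schwarz we may take $\epsilon=\epsilon_0^2/2$.
\end{proof}

Put $v(*)=-q$, and $v(c)=|c|$ for $c\subset\Sigma$. Put $v^+(\emptyset)=0$, and $v^+(c)=v(c)+\epsilon/4$ for the other colours. Suppose that some unordered pairs of a finite set $V$ are coloured. The colouring is \emph{consistent} if every set of at most $k$ vertices, all of whose pairs are coloured, has a colour-preserving map to a valid graph.

\begin{lemma}\label{partial}
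One can compute $W\geq q+1$ with the following property. Give uncoloured pairs the value $v^+=-W$. If $\TM$ never halts, then for every consistent colouring the sum of $v^+$ over ordered pairs of distinct vertices is at most $q|V|$.
\end{lemma}
\begin{proof}
Let $U$ be the number of uncoloured ordered pairs. We bound the sum over coloured pairs by $q|V|+O(U)$, with an explicit constant depending on $q$ and $\epsilon$.

Call a triangle bad if exactly two of its pairs have colour $*$. Its third pair is then uncoloured. Ailon, Charikar and Newman \cite{ACN} show that there is a partition of $V$ for which the number of pairs where ``has colour $*$'' and ``lies within a part'' disagree is at most three times the fractional packing number of bad triangles. Erase the colours of these pairs. This changes the sum over coloured pairs by $O(U)$ and leaves at most $4U$ uncoloured ordered pairs. If the parts have sizes $x_i$, then at least $\|x\|^2-|V|-4U$ ordered pairs have colour $*$.

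Choose a random representative $i$ of each part. Let $D_i$ be $x_i$ plus the sum of $x_j$ over the $j\neq i$ for which $ij$ is uncoloured. Then $U'=\sum x_i(D_i-x_i)$ has mean at most $4U$. Call $i$ \emph{spoiled} if $D_i\geq2x_i$. The sum of $x_iD_i$ over spoiled $i$ is at most $2U'$. An uncoloured pair of unspoiled representatives would satisfy both $x_i<x_j$ and $x_j<x_i$. So the unspoiled representatives form a valid graph, to which Lemma~\ref{graphs} applies.

Fix a label, and let $d_i$ be the sum of $x_j$ over the neighbours of $i$ in this label. Two such neighbours form an uncoloured pair, so every edge $ij$ has $d_i\leq D_j$ and $d_j\leq D_i$. Hence $2\leq tD_i/d_i+D_j/(td_j)$ for every $t>0$. Multiply by $x_ix_j$ and sum over edges with $i$ spoiled. It follows that the ordered edges with a spoiled end have total weight at most $2tU'+(\|x\|^2+U')/t$.

Take $t=2/\epsilon$, sum over the labels, and average over the representatives. The sum of $|c|$ over the ordered pairs of $V$ coloured by subsets of $\Sigma$ is thus at most $(1-\epsilon/2)q\|x\|^2+O(U)$. The lemma follows since $(1+\epsilon/4)(1-\epsilon/2)q\leq q-\epsilon/4$.
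\end{proof}

\paragraph{Models.}
We choose the integers
\[
\Lambda,\quad 1/\delta,\quad H,\quad 1/\xi,\quad N,\quad M,\quad M',\quad D
\]
in this order, each sufficiently large in terms of everything before it. The first three are absolute constants, and the others depend on $\TM$. All requirements on them are explicit estimates, so they can be computed. Terms $O(1/n)$ may depend on all of them.

Let $\zeta\in(0,1)$ satisfy $\zeta^2+\zeta^3=1$, and let $\theta=\zeta^{1/\Lambda}$. We may assume $\theta>0.99$ and $\theta-\theta^2>10\delta$. For a finite set $E$ of integers write $E(y)=\sum_{\ell\in E}y^\ell$.

Give the colours distinct even integers $j_c$, with $j_\emptyset=0$ and $\theta^{2j_c}\leq1/2$ for $c\neq\emptyset$. Let $J_\emptyset=\{0\}$. For $c\neq\emptyset$ let $J_c$ consist of $j_c$ and finitely many positive odd integers, chosen so that
\begin{equation}\label{J}
\xi v(c)<1-J_c(\theta^2)<\xi v^+(c).
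\end{equation}
This can be done greedily, since $\theta^2,\theta^6,\theta^{10},\dotsc$ has ratio above $1/2$ and sum above $2$. These sets are fixed before $N$ is chosen. Put $g=H+\Lambda$, $g'=H+3\Lambda$, $\ell_0=H+(19+4N)\Lambda$, and
\begin{align*}
E_0&=\{g,g'\},\qquad E_1=H+\Lambda\{0,9,11,13,14,15\},\\
I&=\{3,6,7,8,10,12,17\}\cup\{20+4i,\,21+4i:0\leq i<N\},\\
E_c&=E_1\cup(H+\Lambda I)\cup(\ell_0+J_c).
\end{align*}
The elements of $E_0$ and of the sets $E_c$ are \emph{special}, and $L$ is the largest of them. Note that $g\notin E_c$, that $g'\in E_c\setminus E_1$, and that $\ell_0+j_c\in E_{c'}$ only for $c'=c$. Define
\[
f(y)=E_1(y)-E_0(y)=y^Hp(y^\Lambda),\qquad Q_c(y)=2E_1(y)-E_0(y)-E_c(y).
\]
By \eqref{p}, $f\geq0$ on $[0,1]$ and $f(\theta)=0$. The number $z=\zeta^2$ is a root of $1-2z+z^2-z^3$, and hence satisfies $1=z+z^2+z^4$. Moreover,
\begin{multline*}
p(z)-(z^3+z^6+z^7+z^8+z^{10}+z^{12}+z^{17}+z^{19})\\
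=(1-2z+z^2-z^3)(1+z+z^2+z^5+z^6-z^8-z^{12}-z^{13}+z^{15}+z^{16}).
\end{multline*}
Rewriting the highest subtracted term $N$ times by $1=z+z^2+z^4$, we obtain
\begin{equation}\label{Q}
Q_\emptyset(\theta^2)=0,\qquad Q_c(y)=Q_\emptyset(y)+y^{\ell_0}\bigl(1-J_c(y)\bigr).
\end{equation}

Take a finite ground set, an integer $t$, a valid graph, and a list of sets called \emph{seeds}, each labelled by a vertex of the graph. Repetitions are allowed. The \emph{depth} of a set $S$ is $t-|S|$. The resulting \emph{model} consists of the sets $S$ with depth $\ell\in[-D,D]$ such that
\begin{itemize}
\item $S$ contains no seed and $\ell\notin E_0$, or
\item $S$ contains exactly one seed and $\ell\notin E_1$, or
\item $S$ contains exactly two seeds, their pair of labels has colour $c$, and $\ell\notin E_c$.
\end{itemize}
A \emph{$d$-extended model} is defined in the same way, with $\ell\in[-D,D+d]$. Put $m=2D$ and $e=m-1$. A model without seeds is a union of $e$ levels.

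Let $\PP$ be the set of posets that have a least element, have at most $k^22^{m+1}$ elements, and embed in no model. This set is computable. Indeed, suppose that a poset with $s$ elements and a least element embeds in a model. Delete the image of the least element from all sets, adjusting $t$, and discard unused points, seeds and vertices. What remains has at most $sm$ points, $2s$ seeds and $2s$ vertices.

\begin{lemma}\label{lower}
If $\TM$ halts, then for every $d$ there is $\beta>0$ such that, for large $n$, some $d$-extended model on $[n]$ has at least $(e+d+\beta)\mb$ members.
\end{lemma}
\begin{proof}
Let $t=\lfloor n/2\rfloor$ and $s=\lfloor(1-\theta)t\rfloor$. Make each $s$-set a seed independently with probability $\lambda/\binom ts$. Label the seeds independently and uniformly by the vertices of the graph from Lemma~\ref{graphs}. The number of seeds in a set of depth $\ell$ is asymptotically Poisson with mean $\lambda\theta^\ell$. So the expected size of the extended model, divided by $\mb$, tends to
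\[
e+d-\lambda f(\theta)+\tfrac12\lambda^2\,\E Q_c(\theta^2)+O(\lambda^3),
\]
where $c$ is the colour of two independent random vertices. Every label is a perfect matching, so $\E v(c)=0$. By \eqref{J} and \eqref{Q}, $\E Q_c(\theta^2)>0$. Since $f(\theta)=0$, any small $\lambda>0$ works.
\end{proof}

\paragraph{The family below one set.}
The \emph{link} of a set $T$ is the family $G$ of all $A\subset T$ of special size with $T\setminus A\in\F$. Let $\|G\|$ be the sum, over special $\ell$, of the fraction of $\ell$-subsets of $T$ that lie in $G$. Put $\dist(G,G')=\|G\triangle G'\|$. Let $\val(G)$ be $2$ minus the sum of the fractions that do not lie in $G$. Throughout, $|T|=\Theta(n)$.

A \emph{picture} on a set $X$ is given by $Y_1,Y_2\subset X$ and a colour $c$. The \emph{state} of $A\subset X$ is the number of $i$ with $A\subset Y_i$. The picture consists of the sets of special size whose size is not in $E_0$, $E_1$ or $E_c$, according as their state is $0$, $1$ or $2$. In a model, a set $T$ of depth $0$ with at most two seeds has a picture as its link: each seed gives its complement in $T$, and any remaining $Y_i$ is empty. For a picture $\Phi$ on $T$ let $y_1,y_2,y$ be the densities of $Y_1,Y_2,Y_1\cap Y_2$. By inclusion--exclusion,
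\begin{equation}\label{valpic}
\val(\Phi)=-f(y_1)-f(y_2)+Q_c(y)+O(1/n).
\end{equation}
A picture on $X\subset T$ \emph{covers} $X$ if it contains $G\cap2^X$. If there is such a picture, $X$ is \emph{legal}. Subsets of legal sets are legal. Let $\sigma_j$ be the fraction of $j$-subsets of $T$ that are legal, and let $\eta=1-\sigma_M$.

We next define two statistics of the link. Let $|R|=t-3$. A set of size $t-3$ or $t-2$ is \emph{alive} if at least a fraction $\tau=(\theta-2\delta)^g/3$ of its subsets of size $t-g$ are in $\F$. For $a\notin R$ put
\[
Y(a)=\{u\in R:R+a-u\text{ is alive}\},\qquad\delta(a)=|Y(a)|/|R|-\theta.
\]
Let $V=V(R)$ be empty if $R$ is alive. Otherwise let it consist of the $a\notin R$ such that $R+a$ is alive and $|\delta(a)|\leq3\delta$. A \emph{flag} is a tuple $(R,a_1,a_2,a_3)$ with distinct $a_i\notin R$. Its \emph{top} is $T=R+a_1+a_2+a_3$. Give it the value
\[
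K=\one_{a_1,a_2\in V}\Bigl(\frac{|Y(a_1)\cap Y(a_2)|}{|R|}-\theta^2\Bigr)+\one_{a_1\in V}\,\delta(a_1)^2+\one_{a_1,a_2,a_3\in V}.
\]
Then $|K|\leq3$. Fix $R$ with $V\ne\emptyset$, and let $\lambda$ and $\bar\delta$ be the averages of $\one_{a\in V}$ and $\one_{a\in V}\delta(a)$. By Cauchy--Schwarz,
\begin{equation}\label{Kpos}
\E[K\mid R]\geq(\theta\lambda+\bar\delta)^2-\theta^2\lambda^2+\bar\delta^2/\lambda+\lambda^3-O(1/n)\geq-O(1/n).
\end{equation}

A flag \emph{shows} the colour $c$ if the following holds for at least a fraction $1-1/(4k^2)$ of the $M$-sets $X\subset T$ that contain $a_1,a_2,a_3$. Every picture covering $X$ has colour $c$ and, after possibly swapping $Y_1$ and $Y_2$, satisfies
\begin{equation}\label{split}
a_1\in Y_2\setminus Y_1,\qquad a_2\in Y_1\setminus Y_2,\qquad a_3\in Y_1\cap Y_2.
\end{equation}
If $a_1,a_2\in V$, let $\psi$ be the largest $v^+(c)$ over the colours shown, or $-W$ if none is shown. Otherwise let $\psi=0$. The averages of $K$ and $\psi$ over the flags with top $T$ depend only on the link, and we denote them by $K(G)$ and $\psi(G)$.

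The function $Q_\emptyset(y)/y^H$ is $p(y^\Lambda)$ minus a sum of distinct powers of $y$, one of which is $y^{3\Lambda}$. Also $p(z)=(1-z-z^6-z^{10})(1-z^3-z^4-z^5)$ decreases on $[0,\zeta]$. So \eqref{Q} gives
\begin{equation}\label{Qshape}
\begin{aligned}
Q_\emptyset(y)&=-(y-\theta^2)y^H\phi(y)&&\text{on }[1/2,\theta],\\
Q_c(y)&\leq-\Omega(y^H)&&\text{on }[\theta^2+\delta,\theta+\delta].
\end{aligned}
\end{equation}
Here $\phi>0$, and the implied constant and the bounds on $\phi$, $1/\phi$ and $\phi'$ do not depend on $H$ or on later parameters. Put
\[
\kappa_0(y)=2(\theta-y)^2y,\qquad\gamma=\frac{\theta^{2H}\phi(\theta^2)}{\kappa_0(\theta^2)},\qquad\gamma'=\frac{\xi\theta^{2\ell_0}}{\kappa_0(\theta^2)}.
\]
Thus $\gamma=\Theta(\theta^{2H})$, which is negligible compared with $(\theta-2\delta)^H$, and $\gamma'W\leq\gamma$. The next three lemmas bound $\val(G)+\gamma K(G)-\gamma'\psi(G)$. In their proofs we omit terms $O(1/n)$.

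A picture on $T$ is \emph{$\delta$-tame} if, for some $j\in\{0,1,2\}$, we have $|y_i-\theta|\leq\delta$ for $i\leq j$, $Y_i=\emptyset$ for $i>j$, and $y\leq\theta^2+\delta$. Let $c_0=p((\theta-\delta)^\Lambda)/10$.

\begin{lemma}\label{tame}
If $\Phi$ is $2\delta$-tame, then every link $G$ satisfies
\[
\val(\Phi)+\gamma K(G)-\gamma'\psi(G)\leq\tfrac12c_0\dist(G,\Phi)+O(1/n).
\]
\end{lemma}
\begin{proof}
Let $\rho=\dist(G,\Phi)$ and $\delta_i=y_i-\theta$. Suppose first that the link is $\Phi$. A set $T\setminus A$ with $|A|\in\{2,3\}$ is alive exactly when $A$ has positive state, and the fraction in the definition is either $0$ or at least $2\tau$. Also $Y_1\cup Y_2$ has density above $\theta+4\delta$ if $j=2$. So $a_1\in V$ exactly when $\{a_2,a_3\}$ has state $1$ and $\{a_1,a_2,a_3\}$ has state $0$. Hence $a_1,a_2\in V$ exactly when \eqref{split} holds up to a swap, and then $a_3\notin V$. This has probability $\kappa=2(y_1-y)(y_2-y)y$. Therefore
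\[
K(\Phi)\leq\kappa(y-\theta^2)+\sum_{i\leq j}\delta_i^2.
\]
When $\Phi$ is replaced by $G$, each of the random sets $R$, $R+a_i$, $R+a_i-u$ changes its status with probability at most $\rho/\tau$. So the membership of $a_i$ in $V$ changes with probability $O(\rho/\tau\delta)$, and $|K(G)-K(\Phi)|=O(\rho/\tau\delta)$. As $H$ is large, $\gamma|K(G)-K(\Phi)|\leq c_0\rho/4$. It remains to prove
\begin{equation}\label{goal}
\val(\Phi)+\gamma K(\Phi)\leq\gamma'\psi(G)+c_0\rho/4.
\end{equation}

By \eqref{p}, $f(y_i)\geq\Omega\bigl((\theta-2\delta)^H\delta_i^2\bigr)$ for $i\leq j$. If $j\leq1$, then the left side of \eqref{goal} is at most $0$, and $|\psi(G)|=O(W\rho/\tau\delta)$. So \eqref{goal} holds because $\gamma'$ is small.

Let $j=2$. Then $y\geq y_1+y_2-1>1/2$. On $[1/2,\theta^2+2\delta]$ the derivative of $\kappa_0$ is at most a negative constant, and $y^H\phi(y)$ is increasing. By the choice of $\gamma$,
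\[
(y-\theta^2)\bigl(\gamma\kappa_0(y)-y^H\phi(y)\bigr)\leq-\Omega\bigl(\gamma(y-\theta^2)^2\bigr).
\]
Replacing $\kappa_0(y)$ by $\kappa$ adds $O\bigl(\gamma|y-\theta^2|(|\delta_1|+|\delta_2|)\bigr)$. This is absorbed by the right side and by $f(y_1)+f(y_2)$. Thus
\begin{equation}\label{slack}
\val(\Phi)+\gamma K(\Phi)\leq y^{\ell_0}\bigl(1-J_c(y)\bigr)-\Omega\bigl(\gamma(\delta_1^2+\delta_2^2+(y-\theta^2)^2)\bigr).
\end{equation}
Both $y^{\ell_0}$ and $\gamma'$ are exponentially small in $\ell_0$. So \eqref{goal} follows unless $|\delta_1|,|\delta_2|,|y-\theta^2|\leq\ell_0^{-2}$, which we now assume. Then $y^{\ell_0}/\theta^{2\ell_0}\to1$ and $\kappa\to\kappa_0(\theta^2)$ as $N\to\infty$. By the strict inequality \eqref{J}, or trivially if $c=\emptyset$, the right side of \eqref{slack} is at most $\gamma'\kappa v^+(c)$. Since $\xi$ is small, it suffices to prove
\begin{equation}\label{psi}
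\psi(G)\geq\kappa v^+(c)-O(\theta^{-2\ell_0}\rho).
\end{equation}
Here and in the rest of this proof, implied constants may depend on $H$ and $\TM$, but not on $\xi$ or $N$.

We may assume that $\rho$ is at most a small constant times $\theta^{2\ell_0}$. Let $A_1\subset Y_1\setminus Y_2$ and $A_2\subset Y_2\setminus Y_1$ be random $(g-1)$-sets. Call $u\in Y_1\cap Y_2$ \emph{sure} if, with probability at least $1/2$, the link $G$ contains $A_1+u$, $A_2+u$, and some $H$-subset of $A_1\cup A_2$. The picture $\Phi$ contains such sets, so all but a fraction $O(\rho)$ of the elements of $Y_1\cap Y_2$ are sure. Any picture that contains these three sets has $u$ in both of its defining sets.

For $c'\neq c$, the subsets of $Y_1\cap Y_2$ of size $\ell_0+j_{c'}$ belong to $\Phi$ and have density $\Omega(\theta^{2\ell_0})$. So at least half of them are in $G$, while only a fraction $O(\ell_0\rho)$ have an element that is not sure. As $M$ is large, a random $X$ contains, with probability close to $1$, such a member of $G$ together with the three witnesses for each of its elements. Then no picture of colour $c'$ covers $X$.

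Similarly, all but a fraction $O(\rho)$ of the triples that satisfy \eqref{split} in $\Phi$ have the following property. For random $(g-2)$-sets $A_1\subset Y_1\setminus Y_2$ and $A_2\subset Y_2\setminus Y_1$, with probability at least $1/2$ the link $G$ contains $A_1+a_2+a_3$, $A_2+a_1+a_3$, and an $H$-subset of each $A_i+a_i$. These four sets force \eqref{split}, up to a swap, in any picture that contains them. So the flags of these triples show $c$. This proves \eqref{psi}.
\end{proof}

The next lemma makes the error linear in $\eta$.

\begin{lemma}\label{clean}
There are $\beta>0$ and $C$, computable from the parameters up to $N$, with the following property. If $\Phi$ is $\delta$-tame and $\dist(G,\Phi)\leq\beta$, then some $2\delta$-tame picture $\Phi'$ satisfies $\|G\setminus\Phi'\|\leq\frac14\dist(G,\Phi')+C\eta$.
\end{lemma}
\begin{proof}
Choose $\beta\ll\omega\ll\omega'\ll1/L$. The \emph{type} of $u\in T$ is $\{i\leq j:u\in Y_i\}$. Every non-empty type has density at least $\delta$. The \emph{degree} of $u$ in a family is the sum, over special $\ell$, of the fraction of $\ell$-sets through $u$ that lie in it. The average degree is the norm $\|\cdot\|$ of the family. Sets in $G\setminus\Phi$ are \emph{excess}, and sets in $\Phi\setminus G$ are \emph{missing}. An \emph{anchor} is a set $Z$ that has at least $L$ elements of each non-empty type and contains no missing set.

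\emph{Claim.} Suppose that a picture with sets $Y_1^*,Y_2^*$ covers a superset of an anchor $Z$. Then, after renumbering, $Y_i^*\cap Z=Y_i\cap Z$ for $i\leq j$, and $|Y_i^*\cap Z|<L$ for $i>j$. If $j=2$, its colour is $c$.

Indeed, let $i\leq j$. Every $g$-subset of $Y_i\cap Z$ is in $G$, and so lies in $Y_1^*$ or $Y_2^*$. Hence one of these two sets contains all of $Y_i\cap Z$. It contains no other $u\in Z$, because $u$ and $H-1$ elements of type $\{i\}$ form a member of $G$. Now let $i>j$ and suppose $|Y_i^*\cap Z|\geq L$. Then $Y_i^*\cap Z$ contains either an $H$-set not inside $Y_1$ or a $g'$-set inside $Y_1$. Either set is in $G$ but not in the covering picture, a contradiction. Finally, if $j=2$, then $\ell_0+j_{c'}$ elements of type $\{1,2\}$ rule out the colour $c'\neq c$. This proves the claim.

Call $u$ \emph{wild} if its excess degree is above $\omega$ whichever type we give it, all other types being fixed. Let $u$ be wild. For each type, choose a size at which the corresponding excess sets through $u$ have density at least $\omega/L$, and choose $2L$ of these sets at random. Also choose $L$ random elements of each non-empty type. Let $Z$ consist of all chosen elements other than $u$. Since $\beta\ll\omega$, with probability at least $1/2$ these elements are distinct and $Z$ is an anchor.

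In that case $Z+u$ is illegal. For if a picture covers it, consider the $2L$ sets chosen for the type $\{i\leq j:u\in Y_i^*\}$. Each of them must lie in some $Y_i^*$ with $i>j$, contradicting the claim. So a fraction of the $M$-sets through $u$, bounded below in terms of $\omega$ and $L$, are illegal. Hence the wild elements have density $O(\eta)$.

Give each element that is not wild a type with excess degree at most $\omega$, keeping its old type if possible. This changes at most a fraction $\beta/\omega$ of the types. The resulting picture $\Phi'$ is $2\delta$-tame, and $\rho=\dist(G,\Phi')\leq\omega$. From now on all terms refer to $\Phi'$, for which the claim holds too. Elements that are not wild have excess degree at most $2\omega$. Call $u$ \emph{rough} if its missing degree is above $\omega'$. The excess sets with a wild or rough element have norm at most $O(\eta)+2L\omega\rho/\omega'\leq O(\eta)+\rho/8$.

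Let $A$ be any other excess set, and let $Z$ consist of $L$ random elements of each non-empty type. With probability at least $1/2$, the set $Z+u$ is an anchor for every $u\in A$. The sets $A$ for which every such $Z\cup A$ is illegal have norm $O(\eta)$.

For each remaining $A$, take a picture covering such a set $Z\cup A$. Apply the claim to every $Z+u$; the numbering is determined by $Z$. Since $A$ is excess, $A\subset Y_i^*$ for some $i>j$. So $j\leq1$. As $E_1\subset E_c$, the set $A$ has state $0$ in $\Phi'$, and $|A|\in E_0$. Take $u\in A$ of empty type. All $H$-subsets of $A$ through $u$ are missing. If $u$ has missing degree $x\leq\omega'$, then by \eqref{bt} the fraction of $|A|$-sets through $u$ with this property is at most $x^{(|A|-1)/(H-1)}\leq(\omega')^{1/H}x$. So the remaining sets have norm at most $2L(\omega')^{1/H}\rho\leq\rho/8$.
\end{proof}

\begin{lemma}\label{local}
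There is $C'$, computable from the parameters up to $N$, such that every link satisfies
\[
\val(G)+\gamma K(G)-\gamma'\psi(G)\leq C'\eta+O(1/n).
\]
\end{lemma}
\begin{proof}
The left side is at most $3$, so we may assume $\eta<1/2$. We use the following theorem of Alon and Shapira \cite{AS}. Consider constraints of arity $L$ on $t$ variables, each taking four values. If every assignment violates at least $xt^L$ constraints, then the constraints inside a random set of $O_L(x^{-2})$ variables are unsatisfiable with probability at least $1/2$. The implied constant is explicit.

Apply this for each colour. The variables record the membership of the elements of $T$ in $Y_1$ and $Y_2$, and each $L$-set carries the constraint that the picture covers it. A random $M$-set contains many independent samples. So $\eta<1/2$ implies that some picture $\Phi^*$ on $T$ has $\|G\setminus\Phi^*\|\leq\beta'$, where $\beta'=\min(\gamma,c_0\beta/4)$. Let its densities be $y_1\geq y_2\geq y$.

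We have $f'(x)=x^{H-1}(Hp(x^\Lambda)+O(1))$. So $f$ is increasing on each side of $[\theta-\delta/2,\theta+\delta/2]$, and
\begin{equation}\label{fprime}
f'(x)\geq c_0\bigl(E_0'(x)+E_1'(x)\bigr)\qquad\text{on }[0,\theta-\delta].
\end{equation}
If $y_1>\theta+\delta$, then \eqref{valpic} and $Q_c\leq f$ give $\val(\Phi^*)\leq-\Omega((\theta+\delta)^H)+O((\theta+\delta/2)^H)$. If $y_1\leq\theta+\delta$ and $y>\theta^2+\delta$, then \eqref{Qshape} gives $\val(\Phi^*)\leq-\Omega((\theta^2+\delta)^H)$. In both cases $\val(G)\leq\val(\Phi^*)+\gamma\leq-4\gamma$, and we are done.

Otherwise replace, one at a time, each $Y_i$ of density below $\theta-\delta$ by the empty set. This gives a $\delta$-tame picture $\Phi$. Sets that pass from state $2$ to state $1$ can only enter the picture. Sets that pass from state $1$ to state $0$ raise $\val$ by the increment of $f$ over $[y,y_i]$, and contribute the increment of $E_0+E_1$ to the distance. By \eqref{fprime}, $\val(\Phi^*)\leq\val(\Phi)-c_0\dist(\Phi^*,\Phi)$. Every picture $\Psi$ satisfies
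\begin{equation}\label{diff}
\val(G)=\val(\Psi)-\dist(G,\Psi)+2\|G\setminus\Psi\|.
\end{equation}
Taking $\Psi=\Phi^*$ gives $\val(G)\leq\val(\Phi)-c_0\dist(G,\Phi)+2\beta'$. If $\dist(G,\Phi)>\beta$, we are done by Lemma~\ref{tame}. If not, Lemma~\ref{clean} and \eqref{diff} give $\val(G)\leq\val(\Phi')-\frac12\dist(G,\Phi')+2C\eta$, and we apply Lemma~\ref{tame} to $\Phi'$.
\end{proof}

\paragraph{The upper bound.}
Suppose now that $\F$ contains no member of $\PP$. Then each subfamily with a least member and at most $k^22^{m+1}$ members embeds in a model. Such an embedding need not respect sizes or intersections. The next lemma recovers them by counting.

Let $z\subset B\subset T\subset z'$, where $z,z'\in\F$, $|z'\setminus T|=|T\setminus z|=D$ and $|T\setminus B|=M'$. Call $(z,B,T,z')$ \emph{pinned} if, for every $S\in[B,T]$, more than $3/4$ of each of $[z,S]$ and $[S,z']$ lies in $\F$.

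\begin{lemma}\label{pin}
Let $(z,B,T,z')$ be pinned, and let $\pi$ embed $\F\cap[z,z']$ in a model. Let $\hat\pi(S)$ be the union of the images of $\F\cap[z,S]$. Then $\hat\pi$ is an isomorphism from $[B,T]$ onto an interval whose top has depth $0$, and it agrees with $\pi$ on members of $\F$. Consequently the seeds inside $\hat\pi(T)$ define a picture covering $T\setminus B$.
\end{lemma}
\begin{proof}
By counting, $[\pi(z),\hat\pi(S)]$ and $[\hat\pi(S),\pi(z')]$ have dimensions at least those of $[z,S]$ and $[S,z']$. The two dimensions add up to at most $m$, so equality holds for both. If $S\neq S'$ have the same size, then $[z,S]\cup[z,S']$ contains more than $(\frac34+\frac34-\frac12)2^{|S\setminus z|}$ members, so $\hat\pi(S)\neq\hat\pi(S')$. An order-preserving injection between Boolean lattices of equal dimension is an isomorphism. Finally, $\hat\pi(T)\subset\pi(z')$ contains at most two seeds.
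\end{proof}

We discard the members of $\F$ with size outside $[n/4,3n/4]$, whose number is negligible. Take a random maximal chain of $2^{[n]}$, and let $\nu$ be the number of members on it. If $\nu>0$, let $z$ and $z'$ be the smallest and the largest member, and call $|z'\setminus z|$ the \emph{span}. The \emph{root} of the chain is the set $T$ that lies $D$ steps below $z'$. Let $b$ be the number of holes that lie a special number of steps below the root, with $b=0$ if $\nu=0$.

The chain is \emph{pinned} if its span is $m$ and its quadruple $(z,B,T,z')$ is pinned. It is \emph{defective} if its span exceeds $m$, or its span is $m$ and it is not pinned, or its span is below $m$ and $\nu<e$. Chains with $\nu=0$ are defective too. Let $\Delta$ be the probability that the chain is defective.

\begin{lemma}\label{chains}
We have
\[
\E\nu-e\leq\E\bigl[\one_{\rm pinned}(2-b)\bigr]-\E\bigl[\one_{\rm not\ pinned}(b-2)^+\bigr]-\Delta/4.
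\]
Moreover, $2^{[e]}\in\PP$.
\end{lemma}
\begin{proof}
We prove the inequality conditionally on $z$ and $z'$, the case $\nu=0$ being trivial. If the span is at most $m-2$, it follows from $\nu\leq e-b$.

Suppose that the span exceeds $m$. The interval $[z,z']$ has at most $2^m$ members, as otherwise $2^m+1$ of them, including $z$ and $z'$, would embed in no model. Its lowest $D-L-1$ and highest $D-L-1$ levels together contain more than $2^m$ sets, since $D$ is large. These are its smallest levels, so its mass is at most $2(D-L-1)\leq e-L-1$. This suffices.

In the two remaining cases let $b'$ be the number of holes between $z$ and $z'$ that are not counted by $b$. Suppose that the span is $m$, so that $\nu-e=2-b-b'$. In each of the $2^{M'+1}$ intervals in the definition of a pinned quadruple, the special levels hold at most $1/8$ of the sets. The non-members on the other levels form an expected fraction $O(D^{-1/2}\E b')$. By Markov's inequality $\Pr[\text{not pinned}]\leq\E b'/3$, which suffices.

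Suppose that the span is $m-1$, so that $e-\nu=b+b'-1$. Call the chain \emph{full} if $b+b'=0$. It is defective if $b+b'\geq2$. In all cases
\[
e-\nu-(b-2)^+\geq-\one_{\rm full}+\tfrac12\one_{\rm defective}+\tfrac12(b'-1)^+.
\]
Put $h=D+H$ and $w=9\Lambda-1$. Let $A$ and $A'$ be the sets of the chain that lie $h$ and $h+w$ steps below $z'$. Call $[A',A]$ \emph{hot} if some full chain passes through $A$ and $A'$, and a random chain of $[A',A]$ has fewer than $12$ holes on average. At most $9$ levels of $[A',A]$ are special. So, given an interval that is not hot, either no chain is full or $\frac12\E(b'-1)^+\geq1$. It remains to show $\Pr[\text{hot}]\leq\frac14\Pr[\text{defective}]$.

Fix an embedding $\pi$ of $\F\cap[z,z']$ in a model. The image of a full chain misses just one depth. It has a member at depth $g$ or $g'$, which contains a seed, so the missed depth is $H$. Hence, if $[A',A]$ is hot, then $\pi(z')$ has depth $-D$, the set $\pi(A)$ has depth $H+1$ and contains a seed, and $\pi(A')$ has depth $H+9\Lambda$ and contains none.

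For $\Lambda/4\leq i\leq\Lambda/2$, call a member $S$ that lies $h+i$ steps below $z'$ \emph{cold} if $\pi(S)$ has depth $H+i+1$ and contains no seed. The members below a cold set have no images at depths $g$ and $g'$. So a chain through $S$ has at most $(h+i+1)+(m-h-i-3)=m-2$ members, and is defective.

In a hot interval, choose such an $i$ for which only a fraction $O(1/\Lambda)$ of the sets $i$ steps below $A$ are non-members. By Markov's inequality, all but a fraction $O(\Lambda^{-1/2})$ of these sets $S$ are members for which more than half of each of $[A',S]$ and $[S,A]$ lies in $\F$. By counting, each such $S$ is mapped to the level $i$ steps below the top of $[\pi(A'),\pi(A)]$, an interval of the same dimension $w$. Each of the at most two seeds in $\pi(A)$ has an element outside $\pi(A')$. So a fraction at least $i(i-1)/w(w-1)\geq1/2000$ of that level contains no seed. As $\pi$ is injective, at least $1/4000$ of the sets $S$ are cold.

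Conversely, fix a cold $S$. There are $\binom{h+i}i$ choices for $A$ above it. If $A$ is the top of a hot interval, then $\pi(A)$ is obtained from $\pi(S)$ by adding $i$ of the $h+i+1$ elements of $\pi(z')\setminus\pi(S)$, and this completes one of at most two seeds. At most $2\binom{h+i}{i-1}$ choices do so, which is a fraction at most $\Lambda/D$. Summing over $i$ gives $\Pr[\text{hot}]/4000\leq(\Lambda^2/D)\Pr[\text{defective}]$, as required.

The last case used only the embedding $\pi$, and it shows that the mass of $[z,z']$ is at most $e$. So $2^{[e]}$ embeds in no model.
\end{proof}

\begin{lemma}\label{upper}
If $\TM$ never halts and $\F$ contains no member of $\PP$, then $|\F|\leq\bigl(e+O(1/n)\bigr)\mb$.
\end{lemma}
\begin{proof}
Let $\mu(T)=1/\binom n{|T|}$, and consider a random chain through $T$. Let $\mathsf U$ be the event that its largest member lies $D$ steps above $T$, and $\mathsf L$ the event that its smallest member lies $D$ steps below $T$. These events are independent. Denote their probabilities by $\alpha$ and $\alpha'$. Let $X_j$ consist of the first $j$ elements removed from $T$, and let $R=T\setminus X_3$. We count $b$ relative to $T$, so that $\val(T)$, the value of the link of $T$, equals $\E[2-b]$.

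Condition on $X_3$ and on a legal $X_j$ with $j\geq L$, and fix a covering picture. If $X_H$ has state $0$, there are holes $g$ and $g'$ steps below $T$. Otherwise there is a hole $H$ steps below $T$. There is then another one $H+9\Lambda$ steps below $T$, unless the first element outside some $Y_i$ is removed at a time in $(H,H+9\Lambda]$. The probability that it is removed at time $t$ is non-increasing for $t\geq4$. Therefore
\begin{equation}\label{two}
b\geq1\qquad\text{and}\qquad\Pr[b=1]\leq20\Lambda/H.
\end{equation}

Call the chain \emph{gapped} if $b\geq2$ with probability at least $1/2$ when its part between $R$ and $T\setminus X_L$ is resampled. This depends only on the chain from $R$ down, and holds if $X_L$ is legal. Let $s=s(T)$ be the probability that either the chain is gapped and exactly one of $\mathsf U,\mathsf L$ holds, or both hold and the chain is not pinned. If exactly one holds and $b\geq2$, then the chain is defective. Each chain satisfies $\mathsf U$ for at most one $T$, and likewise $\mathsf L$. Hence
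\begin{equation}\label{s}
\sum_T\mu(T)s(T)\leq4\Delta.
\end{equation}

Call $T$ \emph{good} if $s<\alpha\alpha'/100$. Group the chains in Lemma~\ref{chains} by their roots. For good roots use $-(b-2)^+\leq2-b$. For the others use Lemma~\ref{pin}, \eqref{two} and $\alpha\alpha'\leq100s$. This gives
\begin{equation}\label{total}
\E\nu-e\leq\sum_{T\text{ good}}\mu(T)\alpha\val(T)+\frac{8000\Lambda}H\Delta-\frac\Delta4.
\end{equation}

Let $T$ be good, and let $\alpha''$ be the probability that $\mathsf L$ holds and $X_{M'}$ is legal. By Lemma~\ref{pin} and the definition of $s$, each of
\[
\alpha(\alpha'-\alpha''),\qquad(1-\alpha)\alpha'',\qquad\alpha(\sigma_L-\alpha')
\]
is at most $s$. So $\alpha''\geq0.99\alpha'$, $\alpha\geq0.99$ and $\sigma_L\leq1.01\alpha'$. By \eqref{bt}, $\alpha''\leq\sigma_{M'}\leq\sigma_L^2$, which forces $\sigma_L\geq0.98$. Next, $\sigma_L(1-\sigma_L)\leq\sigma_L-\alpha''\leq3s$. Hence $1-\alpha''\leq7s$ and $1-\alpha\leq2s$. Using \eqref{bt} again,
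\begin{equation}\label{good}
\Pr[\text{pinned with root }T\mid T]\geq1-10s,\qquad\eta\leq1-(1-7s)^{M/M'}\leq8sM/M'.
\end{equation}
In particular the good sets have total weight $\sum\mu(T)\leq2$. As $M'$ is large, $C'\eta\leq\gamma s$. Since $|\gamma'\psi-\gamma K|\leq4\gamma$, Lemma~\ref{local} gives
\begin{equation}\label{flags}
\sum_{T\text{ good}}\mu(T)\alpha\val(T)\leq\sum_{T\text{ good}}\mu(T)\,\E[\gamma'\psi-\gamma K\mid T]+36\gamma\Delta+O(1/n).
\end{equation}

The sum on the right runs over flags, each weighted by the probability that a random chain removes $a_1,a_2,a_3$ from its top in this order. We regroup the flags by $R$. Call $R$ \emph{sound} if, with probability at least $1/2$, the chain below it is gapped and satisfies $\mathsf L$. The sound sets have total weight at most $2$. If $T$ is good, then $R$ is unsound with probability at most $20s$, by \eqref{good}. If $T$ is not good, then $R$ is sound with probability at most $2(\alpha\alpha'+s)\leq202s$. By \eqref{s}, the conditions ``$T$ is good'' and ``$R$ is sound'' differ on flags of total weight at most $808\Delta$.

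Call a flag \emph{supported} if, with probability at least $1-1/(4k^2)$, a random chain below $R$ contains sets $z,B$ such that $(z,B,T,z')$ is pinned for some $z'$. By \eqref{good}, the unsupported flags with $R$ sound have weight $O(k^2\Delta)$. For fixed $R$, give a pair $a_1,a_2\in V(R)$ the colour $c$ if some supported flag $(R,a_1,a_2,a_3)$ shows $c$.

This colouring is well defined and consistent. To see this, take at most $k^2$ supported flags with the same $R$, each showing a colour. Some chain below $R$ satisfies both the condition of support and the condition of showing, for all of these flags at once. The corresponding families $\F\cap[z,z']$ have a common least member $z$, so their union embeds in a model. The map $\hat\pi$ of Lemma~\ref{pin} does not depend on the flag. By \eqref{split}, for each flag the sets $\hat\pi(R+a_1)$ and $\hat\pi(R+a_2)$ contain exactly one seed each, and the labels of these two seeds have the colour shown. So sending $a$ to the label of the seed in $\hat\pi(R+a)$ preserves all these colours, as required.

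On a supported flag with $a_1,a_2\in V(R)$, the value $\psi$ is at most the value $v^+$ of the pair $a_1a_2$. By Lemma~\ref{partial},
\[
\sum_{R\text{ sound}}\mu(R)\,\E[\psi\mid R]\leq O(k^2W\Delta)+O(1/n).
\]
Since $N$ is large, $\gamma'k^2W\leq\gamma$. Together with \eqref{Kpos}, this bounds the right side of \eqref{flags} by $O(\gamma\Delta)+O(1/n)$, where the first constant is absolute. As $H$ is large, \eqref{total} now yields $\E\nu\leq e+O(1/n)$.
\end{proof}

\paragraph{A single poset.}
The last lemma merges finitely many forbidden posets into one. It is independent of the preceding ones, and its notation is local.

\begin{lemma}\label{merge}
Given finite posets $P_1,\dotsc,P_h$ with $h\geq2$, one can compute an integer $d$ and a poset $P$ with least element $\hat0$ such that the following holds.
\begin{enumerate}
\item[(a)] The image of any embedding $\pi$ of $P$ in a Boolean lattice contains a copy of some $P_i$ whose sets all have size at least $|\pi(\hat0)|+d$.
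\item[(b)] Suppose that $z,z'\in\F$, that $[z,z']$ has mass above $d$, and that the members containing $z'$ include a copy of some $P_i$. Then $\F$ contains $P$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $G=\sum|P_i|+10$ and $J=G(h-1)$. Let $r$ be large, and put $d=J(2r+1)+r$. A \emph{cloud of dimension $s$} is an antichain of size $\frac582^s$. For $j=1,\dotsc,J$ take
\begin{itemize}
\item antichains $A_j,A_j'$ of size $(1-3\cdot2^{-G-2})2^r$, which also count as clouds of dimension $r$;
\item clouds $B_j,B_j'$ of dimension $r$;
\item a cloud $C_j$ of dimension $(J-j+1)(2r+1)-G$.
\end{itemize}
Take also a cloud $C_{J+1}$ of dimension $r$. The poset $P$ consists of $\hat0$, these clouds, and the $P_i$. Its order is generated by those of the $P_i$ and by
\begin{gather*}
A_j<B_j,\qquad A_j'<B_j',\qquad B_j\cup B_j'<A_{j+1}\cup A_{j+1}'\quad(j<J),\\
A_j\cup A_j'<C_j<P_{\lceil j/G\rceil},\qquad B_J\cup B_J'<C_{J+1}<P_h.
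\end{gather*}

(a) If all images of a cloud of dimension $s$ contain a set $x$, then their union has at least $|x|+s$ elements. Let $x_1=\pi(\hat0)$, and let $x_{j+1}$ be the union of the images of $B_j\cup B_j'$. Then $|x_{j+1}\setminus x_j|\geq2r$. If equality never holds, $P_h$ has the required copy.

Otherwise take the first $j$ with equality. The unions $a,a'$ of the images of $A_j,A_j'$ each have exactly $|x_j|+r$ elements. So $[x_j,a]\cup[x_j,a']$ has $2^{r+1}-2^{r-|a\setminus a'|}$ sets. It holds both antichains, which forces $|a\setminus a'|\geq G$. Thus $|a\cup a'|\geq|x_1|+(j-1)(2r+1)+r+G$. Adding the dimension of $C_j$ gives $|x_1|+d$, so $P_{\lceil j/G\rceil}$ has the required copy.

(b) We may assume that $[z,z']$ is a minimal interval with ends in $\F$ and mass above $d$. We use the given copy for $P_i$, map $\hat0$ to $z$, and embed everything else strictly between $z$ and $z'$.

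Let $\nu$ count the members on a random chain of $[z,z']$. By minimality, from any member other than $z$ onwards the chain has at most $d$ members on average. So $\E\nu\leq d+1$ and $\E\nu^2\leq2(d+1)^2$. Measure heights from $z$. Let $y$ be the set of the chain at height $d$, let $u'$ count the holes up to $y$, and let $\nu'$ count the members strictly above $y$. Given $y$, these two counts are independent. Put $u=\E[u'\mid y]$ and $\rho=\lceil r^{1/5}\rceil$. Call $y$ \emph{heavy} if $\E[\nu\mid y]\geq d-1$, that is, if $\E[\nu'\mid y]\geq u-2$.

\emph{Case 1: some heavy $y$ has $u\leq\rho$.} We lay out intervals in $[z,y]$, starting from $x_1=z$. Given $x_j$, choose sets $a,a'$ between $x_j$ and $x_{j+1}$ as follows. If $\lceil j/G\rceil=i$, let $|a|=|a'|=|x_j|+r$ and $|a\setminus a'|=G$. Otherwise let $|a|=|a'|=|x_j|+r+1$ and $|a\setminus a'|=1$. In both cases let $|x_{j+1}|=|a|+r$.

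Assign $[x_j,a]$, $[x_j,a']$, $[a,x_{j+1}]$, $[a',x_{j+1}]$ to $A_j,A_j',B_j,B_j'$. Fix a maximal chain of $[z,y]$ through all the sets $x_j$ and $a\cup a'$. Assign to $C_j$ the interval of its dimension that starts at $a\cup a'$ and ends on this chain. Do the same for $C_{J+1}$, starting at $x_{J+1}$. These intervals end at height at most $d$. Those of the clouds $C_j$ not attached to $P_i$ end at height at most $d-G+2$.

Split the overlap of the intervals of $A_j$ and $A_j'$ evenly between them, and likewise for $B_j$ and $B_j'$. Keep only the sets within $r^{2/3}$ of the middle of each interval. Up to $O(1)$, the middles for $A_j$, $B_j$, $C_j$ and $C_{J+1}$ are at heights $(2j-\frac32)r$, $(2j-\frac12)r$, $(J+j)r$ and $(2J+\frac12)r$. So the clouds now have disjoint regions. Each region is larger than its cloud by a factor $1+\Omega(1)$, uniformly in $r$.

Permute the elements of $y\setminus z$ at random. The expected fraction of non-members in each region is $O(\rho/\sqrt r)$, so all clouds fit with probability $1-o(1/\rho)$. With probability at least $1/(\rho+1)$, the fixed chain has fewer than $u+1$ holes. Choose an outcome with both properties. Some chain above $y$ has at least $u-3$ members strictly between $y$ and $z'$. Together with the heights $d-G+3,\dotsc,d-1$ of the fixed chain, this gives a chain of at least $G-7$ members. All $P_{i'}$ with $i'\neq i$ embed in it.

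\emph{Case 2: every heavy $y$ has $u>\rho$.} We have $\E[\one_{\rm heavy}(\nu-d+1)]\geq1$, and $\E[(\nu'-u+3)^+\mid y]\geq1$ for heavy $y$. By Cauchy--Schwarz, the first inequality gives $\Pr[\text{heavy}]=\Omega(d^{-2})$, and the second then gives $\Pr[\text{heavy and }\nu'\geq u-3]=\Omega(d^{-6})$. Given $y$, we have $u'\leq u+1$ with probability at least $1/(d+2)$. Mark all members on the chain and its first $\min(u',\rho)$ holes. With probability $\Omega(r^{-7})$ there are at least $d+\rho-3$ marks.

Write $S_t$ for the set of the chain at height $t$. Call $t_1<t_2<t_3$ \emph{bad} if $t_3-t_1\geq r$, either $t_1\leq d$ or $S_{t_1}\in\F$, and $S_{t_2}\in\F$ although members form less than a fraction $(t_3-t_1)^{-20}$ of its level in $[S_{t_1},S_{t_3}]$. Conditioning on $S_{t_1}$ and $S_{t_3}$ shows that the expected number of bad triples is $O(dr^{-18})$. So we can fix a chain with at least $d+\rho-3$ marks and no bad triple.

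Take two marks that are $s\geq r$ apart in the sequence of marks, and $t\geq s$ apart in height. Some member between them is at least $s'=\lfloor s/2\rfloor-\rho$ steps from both. Hence their interval has at least $\binom t{s'}t^{-20}\geq\binom s{s'}s^{-20}\geq2^ss^{-21}$ members.

Put $\rho'=\lfloor\rho/(4J+2)\rfloor$. Cut the start of the sequence of marks into $2J+1$ consecutive blocks of $r+\rho'$ steps. Assign the interval of block $2j-1$ to $A_j\cup A_j'$, and that of block $2j$ to $B_j\cup B_j'$. Assign the interval spanned by blocks $2j,\dotsc,2J+1$ to $C_j$, and that of the last block to $C_{J+1}$. Each cloud has at least $2^{\rho'}r^{-O(1)}$ times as many members available as it needs. So we can embed the clouds disjointly, from the smallest to the largest. At least $\rho/2-5\geq G$ marks lie above all blocks, above height $d$, and below $z'$. They are members, and they accommodate all $P_{i'}$ with $i'\neq i$.
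\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Compute $\PP$, and apply Lemma~\ref{merge} to it to obtain $P$ and $d$. By part (a) of that lemma, a copy of $P$ in a $d$-extended model would give a copy of a member of $\PP$ at depths at most $D$, that is, in a model. So every $d$-extended model is $P$-free.

An extended model without seeds is a union of $e+d$ levels, so $l(P)\geq e+d$. On the other hand, in $2^{[e+d]}$ the interval $[\emptyset,[d]]$ has mass $d+1$, and the sets containing $[d]$ form a copy of $2^{[e]}\in\PP$. By Lemma~\ref{merge}(b), $2^{[e+d]}$ contains $P$. Hence $l(P)=e+d$.

If $\TM$ halts, Lemma~\ref{lower} gives part (b) of the theorem.

Suppose that $\TM$ never halts, and let $\F$ be $P$-free. Let $\F'$ consist of the members that contain the top of an interval with ends in $\F$ and mass above $d$. Conditioning on the extreme members of $\F\setminus\F'$ on a random chain gives $|\F\setminus\F'|\leq d\mb$. Every poset in $\PP$ has a least element, so by Lemma~\ref{merge}(b) none of them embeds in $\F'$. By Lemma~\ref{upper}, $|\F'|\leq(e+O(1/n))\mb$. The $e+d$ middle levels give the matching lower bound, which proves part (a).
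\end{proof}

\section*{Concluding remarks}
The posets in Theorem~\ref{main} are enormous, and their height grows with the machine. It would be interesting to know whether the problem stays undecidable for posets of bounded height. The first case to settle is whether one can decide if a poset of height two satisfies $\ex(P,n)=(1+o(1))\mb$.

The theorem concerns exact comparison. The gain in Lemma~\ref{lower} tends to zero as the valid graph grows, so the proof does not rule out an algorithm that approximates $\limsup\ex(P,n)/\mb$ to any prescribed accuracy. We do not know whether there is one.

\end{document}
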